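\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\ED}{\mathrm{ED}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\title[Order-Optimal Codes for Insertions and Deletions]{List Decoding at Twice the Shannon Redundancy Implies Order-Optimal Explicit Codes for Insertions and Deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
List-decoding capacity is known to imply Shannon capacity. We prove an algorithmic statement in the opposite direction, at the price of a factor of two. There is an explicit sketch of $2K+\eps n$ bits from which one can list, in polynomial time, all words that have this sketch and have probability at least $2^{-K}$ under a given product distribution. The list has constant size, and the sketch does not depend on the distribution. We use this to construct, for every fixed small $\delta$, explicit binary codes of rate $1-O(\delta\log\frac1\delta)$ that correct a $\delta$-fraction of insertions and deletions in polynomial time. This is optimal up to the implied constant, and improves on the rate $1-O(\delta\log^2\frac1\delta)$ of Cheng, Jin, Li and Wu and of Haeupler.
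\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A code of length $n$ over an alphabet $\Sigma$ is a set $C\subseteq\Sigma^n$ of words that a sender may transmit. Its \emph{rate} is $R=\frac{\log|C|}{n\log|\Sigma|}$, and its \emph{redundancy} is $1-R$. For each kind of noise, one wants to know how little redundancy lets the receiver undo the noise, and whether that redundancy can be reached with efficient algorithms.

For random noise, the redundancy needed is an entropy: it is the receiver's uncertainty about the transmitted word. On the $q$-ary symmetric channel with error probability $p$ this is the $q$-ary entropy $h_q(p)$, and it is attained by explicit codes with polynomial-time decoders \cite{For66,Ari09}.

The same quantity governs adversarial noise, if the receiver may output a short list. A code is \emph{$(p,L)$-list-decodable} if no Hamming ball of radius $pn$ holds more than $L$ codewords, and the least redundancy that allows a bounded list is again $h_q(p)$. Pernice, Sprumont and Wootters \cite{PSW24} explained half of this coincidence. They showed that a linear code of large enough distance that achieves list-decoding capacity also achieves Shannon capacity (see also \cite{KH26}). They observed that the converse fails for Reed--Muller codes, and asked when it holds.

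From the point of view of algorithms, the converse direction is the one that is missing. The difficulty is that an adversary can spread its errors unevenly. The usual remedy is multilevel concatenation, with one level for each dyadic range of local error densities. Every level must be prepared to meet the whole error budget, and this costs a logarithmic factor \cite{GR09}. For substitutions, the loss can be reduced to a constant by methods specific to the Hamming metric \cite{SS96,CRVW02}. For \emph{insertions and deletions} it has persisted. The optimal redundancy for a $\delta$-fraction of such edits is $\Theta(\delta\log\frac1\delta)$ \cite{Lev66}, while the best efficient binary codes we are aware of have redundancy $O(\delta\log^2\frac1\delta)$ \cite{CJLW18,Hae19}. Closing this gap is a well-known problem; see the survey \cite{HS21}.

\vspace{.3cm}
\paragraph{\textbf{Our question.}}
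Is a Shannon-type bound on the receiver's uncertainty enough, by itself, to allow efficient list decoding against an adversary? We show that it is, with twice the redundancy, however the uncertainty is distributed. We then use this to remove the extra logarithm for insertions and deletions.

\subsection{Our Results}\label{sec:results}
Our main result is the following.

\begin{theorem}\label{thm:insdel}
There are absolute constants $C,\delta_0>0$ such that the following holds for every fixed $\delta\in(0,\delta_0)$. For every sufficiently large message length, there is a binary code of rate at least $1-C\delta\log\frac1\delta$ that uniquely corrects any $\delta$-fraction of insertions and deletions. The code can be constructed, encoded and decoded in deterministic polynomial time.
\end{theorem}

A substitution is one deletion and one insertion, so the Hamming bound shows that such a code has redundancy at least $h_2(\delta/2)-o(1)$. Thus Theorem~\ref{thm:insdel} is optimal up to the value of $C$.

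Theorem~\ref{thm:insdel} rests on a general statement that is not tied to any one channel. Suppose that the receiver's knowledge of a word $x\in\Sigma^n$ is given by probability distributions $w_1,\dots,w_n$ on $\Sigma$. Define the \emph{cost} of $x$ by
\[
\mathrm{cost}_w(x):=\sum_{i=1}^n\log\frac{1}{w_i(x_i)}.
\]
If $x$ were drawn from $w$, its expected cost would be its Shannon entropy. Below, $x$ and $w$ are both chosen adversarially.

\begin{theorem}\label{thm:soft}
For every finite alphabet $\Sigma$ and every $\eps>0$ there is a constant $L$ such that the following holds. For all sufficiently large $n$ and all integers $K\geq0$, there is a map $\sigma$ from $\Sigma^n$ to bit strings of length at most $2K+\eps n$ such that, for all distributions $w_1,\dots,w_n$ on $\Sigma$ and every string $\beta$,
\[
\big|\{x\in\Sigma^n:\ \sigma(x)=\beta,\ \mathrm{cost}_w(x)\leq K\}\big|\leq L.
\]
Both $\sigma$ and, given $w$ and $\beta$, this set can be computed in deterministic polynomial time.
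\end{theorem}

We call $\sigma(x)$ a \emph{sketch} of $x$. For $K\leq n\log|\Sigma|$, any such sketch needs $K-O(1)$ bits, by the pigeonhole principle. Taking $w_i$ to be the posterior distribution on the $q$-ary symmetric channel gives the following special case.

\begin{corollary}\label{cor:hamming}
For all $q\geq2$, $0<p<1-1/q$ and $\eps>0$, there is a polynomial-time computable partition of $[q]^n$ into at most $q^{(2h_q(p)+\eps)n}$ codes, each of which is $(p,O(1))$-list-decodable in polynomial time.
\end{corollary}

See Section~\ref{sec:main} for the proofs of all three statements.

\begin{remark}[The factor of two]
Theorem~\ref{thm:soft} falls short of capacity. Polynomial-time list decoding of binary codes at redundancy $h_2(p)+\eps$ remains open, and we do not characterize the individual codes for which the converse of \cite{PSW24} holds. For Hamming errors alone, redundancy $O(h_2(p))$ was already known. What matters in Theorem~\ref{thm:soft} is that one sketch serves every $w$, with a loss that does not depend on $\Sigma$ or on how unevenly the cost is spread.
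\end{remark}

\begin{remark}[Scope of Theorem~\ref{thm:insdel}]
The exponent of the running time depends on $\delta$, and we have not tried to optimize $C$. The constructions of \cite{CJLW18,Hae19} also handle $\delta=o(1)$, and they give document exchange protocols for arbitrary strings. We do not improve on them in those settings.
\end{remark}

\subsection{Overview of Techniques}\label{sec:tech}
To prove Theorem~\ref{thm:soft}, we pack $x$ into $N$ symbols of a large but fixed field $\F_q$, and send its syndrome with respect to an algebraic geometry code. The receiver must then find a function $f$ on a curve, given soft information about its values at $N$ points.

We interpolate a differential equation $Q(f,f',f'',\dots)=0$. The receiver knows nothing about the derivatives of $f$, so we ask that $Q$ vanish to a prescribed order \emph{whatever they are}. This is affordable because the derivatives are not independent: they all come from one power series. Give the $j$-th derivative weight $j+1$. Monomials of bounded weight are then integer partitions, and we choose the weight bound so that their number grows by a factor of about $e$ whenever the bound grows by $T$. Fixing the value of $f$ at a point removes one variable, which divides the number of monomials by about $T$. In exchange we can demand vanishing to order about
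\[
T\ln\big(T\,w_u(a)\big)
\]
at the $u$-th point, for all candidate values $a$ at once. A typical monomial has degree about $T\ln T$. Comparing zeros and poles, we find that each redundant symbol pays for $\log T$ bits of cost. Derivatives have extra poles, which limits $T$ to about the ratio of the number of points to the genus. That ratio is about $\sqrt q$, and this is the source of the factor of two.

In fixed characteristic the equation can have exponentially many solutions. We show that they have few distinct truncated expansions at any given point, however singular the equation is there. A short second sketch then leaves a constant number of them.

To prove Theorem~\ref{thm:insdel}, we cut $x$ into blocks of large constant length $B$. If the receiver knew roughly where each block lies in the received word, then a block with $\kappa$ edits would cost about $\kappa\log(B/\kappa)$. The total would be $O(\delta n\log\frac1\delta)$, and Theorem~\ref{thm:soft} would finish the job. The problem is to locate blocks in long regions where the edit density $\eta$ is much larger than $\delta$.

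For this we use the Hamming weights of consecutive windows of length $a$. These take only $O(\frac{\log a}{a})$ bits per position, and yet in a pseudorandom string they locate a block under edits of density $a^{-4/5}$. This gain in the exponent drives a recursion. Suppose that all but an $O(\delta/\eta)$ fraction of the blocks have been dealt with. We can then afford to deliver window weights with $a\approx1/\eta$, because only the remaining blocks are charged for them. This lets us deal with blocks of edit density up to about $\eta^{4/5}$. The step costs $O(\delta n\log\frac1\eta)$ bits, and these costs form a geometric series.

\subsection{Related Work}\label{sec:related}

\paragraph{\textbf{Insertions and deletions.}}
Schulman and Zuckerman \cite{SZ99} gave the first efficient codes of constant rate for a constant fraction of edits. Redundancy $\widetilde O(\sqrt\delta)$ was obtained in \cite{GW17,GL16}, and synchronization strings \cite{HS17} gave near-optimal codes over large alphabets. The bound $O(\delta\log^2\frac1\delta)$ is due to Cheng, Jin, Li and Wu \cite{CJLW18} and to Haeupler \cite{Hae19}. We borrow from \cite{HS17,CJLW18} the use of monotone matchings and of strings with few self-matches, and from \cite{CJLW18} the use of an almost independent mask. Our passage from list decoding to unique decoding is a form of the syndrome compression of Sima, Gabrys and Bruck \cite{SGB20}.

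\vspace{.3cm}
\paragraph{\textbf{Algebraic list decoding.}}
Choosing vanishing orders according to soft information goes back to Guruswami and Sudan \cite{GS99} and to Koetter and Vardy \cite{KV03}. Differential equations were used to decode multiplicity codes in \cite{Kop15,GW13}. The idea of interpolating with derivatives that the receiver has never seen is not ours. It comes from the recent Reed--Solomon decoders of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26} and of Jeronimo \cite{Jer26}. We use no theorem from those papers. Section~\ref{sec:interp} gives a self-contained version for arbitrary weights on a curve, with a count that loses only $O(1)$ bits per symbol. Our local analysis of the equation adapts the root-finding method of Roth and Ruckenstein \cite{RR00}. Pruning a large structured list by additional constraints follows Guruswami and Xing \cite{GX22}.

\section{Conventions and Preliminaries}

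We write $\log$ for the logarithm to base $2$. Distributions given as input have rational probabilities, and we ignore the rounding of logarithms, for which the constants below leave room.

\subsection{Edit Distance}
The \emph{edit distance} $\ED(x,y)$ is the least number of insertions and deletions that turn $x$ into $y$.

\begin{fact}\label{fact:ball}
Let $z$ be a binary string of length at most $2B$, and let $0\leq\kappa\leq B$ be an integer. At most $(17B/\kappa)^\kappa$ strings of length $B$ are within edit distance $\kappa$ of $z$. (For $\kappa=0$ we read this as $1$.)
\end{fact}
\begin{proof}
Choosing the deleted positions, the inserted positions and the inserted bits gives at most $\sum_{i\leq\kappa}\binom{3B}{i}2^i\leq(6eB/\kappa)^\kappa$ strings.
\end{proof}

\subsection{Function Fields}
We use the following tower of Garcia, Stichtenoth and R\"uck.

\begin{fact}[\cite{GSR03}]\label{fact:tower}
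Let $\ell$ be an odd prime, $q=\ell^2$ and $m=2^h$. Let $F=\F_q(\zeta_0,\dots,\zeta_h)$, where $\zeta_{i+1}^2=(\zeta_i^2+1)/(2\zeta_i)$. Put $\zeta=\zeta_0$ and $\rho=\zeta(\zeta^4-1)$. Then $F$ has degree $m$ over $\F_q(\zeta)$, the pole of $\zeta$ is totally ramified, and every other ramified place lies over a zero of $\rho$. Moreover, there are $2(\ell-1)$ elements $\alpha\in\F_q$, none of them a zero of $\rho$, such that the place $\zeta=\alpha$ splits completely in $F$.
\end{fact}

Let $P_\infty$ be the pole of $\zeta$ in $F$. Let $P_1,\dots,P_N$ be the rational places over these $\alpha$, so that $N=2(\ell-1)m$. All ramification indices are powers of $2$, hence tame, and the Hurwitz formula bounds the genus by $g\leq2m+1$.

Let $R(j)$ be the space of functions whose only pole is $P_\infty$, of order at most $j$. By Riemann--Roch, $\dim R(j)\geq j+1-g$ for every integer $j$. A nonzero element of $R(j)$ has at most $j$ zeros, counted with multiplicity.

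Since $\zeta_h$ has a simple pole at $P_\infty$, we have $F=\F_q(\zeta_0,\zeta_h)$, and repeated resultants give a plane model of degree at most $2m$. So for fixed $\ell$, bases of $R(j)$ and their expansions at the places $P_u$ can be computed in time polynomial in $m$, $j$ and the precision \cite{Hes02}.

For $0\leq j<\ell$, write $f^{[j]}=\frac1{j!}\frac{d^jf}{d\zeta^j}$. At a place $P_u$ over $\alpha$, the function $t=\zeta-\alpha$ is a local parameter. If $f=\sum_i f_it^i$, then
\begin{equation}\label{eq:hasse}
f^{[j]}=\sum_i\binom ij f_it^{i-j}.
\end{equation}
We use the same notation for formal power series.

\begin{lemma}\label{lem:poles}
If $f\in R(k)$ and $j<\ell$, then $\rho^jf^{[j]}\in R(k+5mj)$.
\end{lemma}
\begin{proof}
Differentiation preserves regularity at unramified finite places. At a place over a zero of $\rho$ with ramification index $\nu$, the differential $d\zeta$ has valuation $\nu-1$. So differentiation lowers valuations by at most $\nu$, which is the valuation of $\rho$. At $P_\infty$, the differential $d\zeta$ has valuation $-m-1$, so differentiation does not lower valuations, while $\rho$ has a pole of order $5m$.
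\end{proof}

\subsection{Known Constructions}
We need three standard objects. The first is the folded Reed--Solomon code \cite{GR08}, with the algorithm of \cite{GW13} and the list size bound of \cite{KRSW18}.

\begin{fact}\label{fact:frs}
For every $L_0\geq1$ and $\gamma\in(0,1)$ there are constants $m_0$ and $L$ with the following property. For all large $N_0$ and every prime power $q_0>m_0N_0$, there is an explicit $\F_{q_0}$-linear code in $(\F_{q_0}^{m_0})^{N_0}$ of rate at least $1-\gamma$ such that any product of $N_0$ sets of size at most $L_0$ contains at most $L$ codewords. These codewords can be found deterministically in time $q_0^{O(1)}$.
\end{fact}

\begin{fact}[\cite{NN93,AGHP92}]\label{fact:mask}
For all $n$, $r$ and $\gamma>0$, there is an explicit multiset of $\mathrm{poly}(2^r,\log n,1/\gamma)$ strings in $\{0,1\}^n$ such that any $r$ coordinates of a random member are within statistical distance $\gamma$ of uniform.
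\end{fact}

\begin{fact}[\cite{SZ99}]\label{fact:sz}
There is an absolute constant $c>0$ such that $r$ bits can be encoded into $O(r)$ bits, and recovered after any $cr$ insertions and deletions, in deterministic polynomial time.
\end{fact}

\section{A Differential Equation from Soft Information}\label{sec:interp}

Throughout this section and the next, $\ell$ is a sufficiently large fixed prime, $q=\ell^2$, and
\begin{equation}\label{eq:params}
T=\left\lfloor\frac{\ell}{\ln^2\ell}\right\rfloor,\qquad s=\lceil T\ln T\rceil,\qquad d=\lfloor2T(\ln T+2)\rfloor.
\end{equation}
Thus $s,d<\ell$, $20mT\leq N$ and $g\leq N$.

Give a variable with index $j$ the \emph{weight} $j+1$. A monomial with exponent vector $b$ then has degree $|b|=\sum_jb_j$ and weight $\|b\|=\sum_j(j+1)b_j$. We begin by choosing the monomials to interpolate with.

\begin{lemma}\label{lem:count}
There are an integer $E$ and a nonempty set $\cB$ of exponent vectors $b=(b_0,\dots,b_s)$, all with $\|b\|\leq E$ and $|b|\leq d$, such that the following hold.
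\begin{enumerate}[label=(\roman*)]
\item The average of $|b|$ over $\cB$ is at most $T(\ln T+2)$, and the average of $\|b\|$ is at most $4T^2$.
\item For every $i\geq0$, the number of monomials of weight at most $E+i$ in the infinitely many variables $y_1,y_2,\dots$ is at most $41\,|\cB|\,e^{i/T}/T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z(z)$ be the number of vectors $(b_0,\dots,b_s)$ of weight at most $z$. This grows polynomially in $z$, so some integer $E\geq0$ maximizes $Z(z)e^{-z/T}$. For every integer $z$ we then have
\begin{equation}\label{eq:tangent}
Z(z)\leq Z(E)\,e^{(z-E)/T}.
\end{equation}

Let $b$ be uniform among the $Z(E)$ vectors of weight at most $E$. For $r\geq1$,
\[
\Pr[b_j\geq r]=\frac{Z(E-r(j+1))}{Z(E)}\leq e^{-r(j+1)/T},
\]
so $\mathbb E[b_j]\leq1/(e^{(j+1)/T}-1)$. Comparing sums with integrals,
\begin{align*}
\mathbb E|b|&\leq T+\int_1^\infty\frac{dz}{e^{z/T}-1}=T-T\ln(1-e^{-1/T})\leq T(\ln T+2),\\
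\mathbb E\|b\|&\leq\int_0^\infty\frac{z\,dz}{e^{z/T}-1}=\frac{\pi^2T^2}{6}\leq2T^2.
\end{align*}
Let $\cB$ consist of those vectors with $|b|\leq d$. By Markov's inequality, $|\cB|\geq Z(E)/2$. Passing to $\cB$ does not raise the average degree and at most doubles the average weight. This proves (i).

For (ii), let $Z_1(z)$ count the monomials of weight at most $z$ in the variables with indices $1,\dots,s$. Each of them can be multiplied by $T$ different powers of the variable with index $0$ while keeping the weight at most $z+T$. Hence, by \eqref{eq:tangent},
\[
Z_1(z)\leq\frac{Z(z+T)}{T}\leq\frac eT\,Z(E)\,e^{(z-E)/T}.
\]
To allow indices larger than $s$, we sum this bound over all monomials in those variables. This multiplies it by
\[
\prod_{j>s}\big(1-e^{-(j+1)/T}\big)^{-1}\leq\exp\Big(2\sum_{j>s}e^{-(j+1)/T}\Big)\leq\exp\big(2Te^{-s/T}\big)\leq e^2.
\]
So the count in (ii) is at most $e^3Z(E)e^{i/T}/T$. Since $Z(E)\leq2|\cB|$ and $2e^3<41$, we are done.
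\end{proof}

For $Q$ a polynomial in $Y_0,\dots,Y_s$, we abbreviate $Q(f^{[0]},\dots,f^{[s]})$ by $Q[f]$.

\begin{theorem}\label{thm:interp}
Let $w_1,\dots,w_N$ be distributions on $\F_q$, let $K\geq0$, and suppose that
\begin{equation}\label{eq:k}
k:=N-\left\lceil\frac{K\ln2+48N}{\ln T}\right\rceil
\end{equation}
is nonnegative. Let $D=\lceil Tk\ln T+45TN\rceil$. One can compute in polynomial time a nonzero polynomial $Q$ in $Y_0,\dots,Y_s$, of total degree at most $d$ and with coefficients in $R(D)$, such that $Q[f]=0$ for every $f\in R(k)$ with
\[
\mathrm{cost}_w\big(f(P_1),\dots,f(P_N)\big)\leq K.
\]
\end{theorem}
\begin{proof}
We look for $Q$ of the form
\[
Q=\sum_{b\in\cB}A_b\,\rho^{\|b\|}\,Y_0^{b_0}\cdots Y_s^{b_s},\qquad A_b\in R\big(D-k|b|-5m\|b\|\big).
\]
By Lemma~\ref{lem:poles}, $Q[f]\in R(D)$ for every $f\in R(k)$. By Riemann--Roch and Lemma~\ref{lem:count}(i), these polynomials form an $\F_q$-space of dimension at least
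\begin{equation}\label{eq:unknowns}
|\cB|\big(D+1-g-T(\ln T+2)k-20mT^2\big)>41\,TN\,|\cB|.
\end{equation}

For $u\in[N]$ and $a\in\F_q$, put
\[
\mu_u(a)=\max\big\{0,\lfloor T\ln(Tw_u(a))\rfloor\big\}.
\]
Expand the coefficients of $Q$ in the local parameter $t$ at $P_u$, and let
\[
\varphi=a+y_1t+y_2t^2+\cdots,
\]
where the $y_j$ are indeterminates. We impose the condition
\begin{equation}\label{eq:vanish}
Q[\varphi]\equiv0\pmod{t^{\mu_u(a)}}\quad\text{identically in }y_1,y_2,\dots.
\end{equation}

We count the linear constraints in \eqref{eq:vanish}. By \eqref{eq:hasse}, the coefficient of $t^i$ in $\varphi^{[j]}$ is either a constant or a multiple of $y_{i+j}$, so it has weight at most $(j+1)+i$. The coefficients of $Q$ are regular at $P_u$. Therefore the coefficient of $t^i$ in $Q[\varphi]$ is a polynomial in $y_1,y_2,\dots$ of weight at most $E+i$. By Lemma~\ref{lem:count}(ii), if $\mu=\mu_u(a)>0$ then the number of constraints is at most
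\[
\frac{41|\cB|}{T}\sum_{i<\mu}e^{i/T}\leq41|\cB|\,e^{\mu/T}\leq41|\cB|\,T\,w_u(a).
\]
If $\mu=0$ there are none. Summing over $a$ and $u$ gives at most $41\,TN|\cB|$ constraints. By \eqref{eq:unknowns}, linear algebra finds a nonzero solution $Q$.

Now let $f\in R(k)$ have cost at most $K$. By \eqref{eq:vanish}, the number of zeros of $Q[f]$ is at least
\begin{align*}
\sum_u\mu_u(f(P_u))&\geq TN\ln T-TK\ln2-N\\
&\geq Tk\ln T+48TN-N>D,
\end{align*}
where the second line uses \eqref{eq:k}. Since $Q[f]\in R(D)$, it is zero.
\end{proof}

\section{From the Equation to a Short List}\label{sec:list}

We first show that the solutions of a differential equation have few truncated expansions. The lemma makes no assumption that the equation is nonsingular.

Call a nonzero polynomial over $\F_q((t))$ \emph{normalized} if the least valuation of its coefficients is $0$. Every nonzero polynomial can be normalized by dividing it by a power of $t$.

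\begin{lemma}\label{lem:local}
Let $Q\in\F_q((t))[Y_0,\dots,Y_s]$ be nonzero and of total degree at most $d$, and let $M\geq1$. There is a set $\cJ\subseteq\F_q^M$ with
\[
|\cJ|\leq(M+1)^d\,q^{(s+1)(d+1)+sM/\ell}
\]
that contains $(\varphi_0,\dots,\varphi_{M-1})$ for every $\varphi=\sum_i\varphi_it^i\in\F_q[[t]]$ with $Q[\varphi]=0$. The set $\cJ$ can be computed from $Q_0\bmod t^{dM+1}$, where $Q_0$ is the normalization of $Q(U_0,t^{-1}U_1,\dots,t^{-s}U_s)$.
\end{lemma}
\begin{proof}
Write $U=(U_0,\dots,U_s)$ and $c(i)=\big(\binom i0,\dots,\binom is\big)\in\F_q^{s+1}$. Given $\varphi_0,\varphi_1,\dots$, define $Q_{i+1}(U)$ to be the normalization of $Q_i(\varphi_ic(i)+tU)$. Let $G_i=Q_i\bmod t$. This is a nonzero polynomial over $\F_q$ that depends only on $\varphi_0,\dots,\varphi_{i-1}$. Let $\cJ$ be the set of $(\varphi_0,\dots,\varphi_{M-1})$ for which $G_0,\dots,G_M$ are all nonconstant.

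Suppose that $Q[\varphi]=0$. By \eqref{eq:hasse} and induction, $Q_i$ vanishes at $\sum_{j\geq i}\varphi_jt^{j-i}c(j)$. Hence $G_i(\varphi_ic(i))=0$, and $G_i$ is nonconstant. So $\cJ$ contains the truncation of every solution.

To bound $|\cJ|$, we examine one step. Write
\[
Q_i(\varphi_ic(i)+U)=\sum_jH_j(U),
\]
with $H_j$ homogeneous of degree $j$. Let $r$ be least such that $H_r\not\equiv0\pmod t$. Then $Q_{i+1}=t^{-\lambda}\sum_jt^jH_j$ for some $\lambda\leq r$, and so
\begin{equation}\label{eq:degree}
\deg G_{i+1}\leq\lambda\leq r\leq\deg G_i\leq d.
\end{equation}
In particular each step loses at most $d$ digits of precision, which proves the last assertion of the lemma.

Call step $i$ \emph{steady} if $\deg G_{i+1}=\deg G_i$. By \eqref{eq:degree}, at most $d$ steps are not steady. In a steady step we have $\deg G_{i+1}=\lambda=r=\deg G_i$. Then $H=H_r\bmod t$ is the top-degree homogeneous part of both $G_i$ and $G_{i+1}$, and
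\[
G_i(U)=H\big(U-\varphi_ic(i)\big).
\]
Suppose that two different values of $\varphi_i$ give a steady step after the same prefix. Then $H$ is invariant under translation by a nonzero multiple of $c(i)$, and hence by all integer multiples of that vector. Since $\deg H<\ell$, this forces
\begin{equation}\label{eq:free}
\sum_{j=0}^s\binom ij\frac{\partial H}{\partial U_j}=0.
\end{equation}
Call a steady step \emph{free} if \eqref{eq:free} holds. At a steady step that is not free, $\varphi_i$ is determined by the prefix.

As $1\leq\deg H<\ell$, some partial derivative of $H$ is nonzero. So for fixed $H$, equation \eqref{eq:free} implies that $i$ is a root of a nonzero polynomial of degree at most $s$ over $\F_q$. This holds for at most $s$ residues $i$ modulo $\ell$. The steady steps form at most $d+1$ runs, and $H$ is constant on each run. Hence at most $sM/\ell+s(d+1)$ steps are free.

An element of $\cJ$ is determined by its set of non-steady steps, together with the sequence of values $\varphi_i$ at the non-steady and free steps. There are at most $(M+1)^d$ choices for the former and at most $q^{d+s(d+1)+sM/\ell}$ for the latter.
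\end{proof}

Next we show that a short sketch turns small local lists into a small global list.

\begin{lemma}\label{lem:prune}
For every finite alphabet $\Gamma$ and integer $\Lambda\geq2$ there is a constant $L$ such that the following holds for all large $N'$. There is a map $\tau$ from $\Gamma^{N'}$ to strings of at most $(3\log\Lambda+1)N'$ bits such that any product of $N'$ sets of size at most $\Lambda$ contains at most $L$ words with a given value of $\tau$. Both $\tau$ and these words can be computed in deterministic polynomial time.
\end{lemma}
\begin{proof}
We may assume that $|\Gamma|\geq2$. Fix an integer $L_0>\Lambda\log|\Gamma|$, and apply Fact~\ref{fact:frs} with $\gamma=1/(4\log|\Gamma|)$. Let $q_0$ be the least power of two above $m_0N'$, and let
\[
r=\left\lfloor\frac{m_0\log q_0}{\log|\Gamma|}\right\rfloor=\Theta(\log N').
\]
Split the word into $N_0=\lceil N'/r\rceil$ groups of $r$ symbols, padding with known symbols. Fix an injection of $\Gamma^r$ into $\F_{q_0}^{m_0}$.

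We want a hash function on $\Gamma^r$, with $\lceil3r\log\Lambda\rceil$ output bits, under which no $L_0+1$ words from one product of $r$ sets of size at most $\Lambda$ have the same value. For a random function, the expected number of violations is at most
\[
|\Gamma|^{\Lambda r}\cdot\Lambda^{r(L_0+1)}\cdot\Lambda^{-3rL_0}\leq\big(|\Gamma|^\Lambda2^{-L_0}\big)^r<1.
\]
The domain, the range and the number of possible violations all have size $2^{O(r)}$. So the method of conditional expectations finds such a function in polynomial time.

Let $\tau$ consist of the hash of every group, and the syndrome of the sequence of groups with respect to the code of Fact~\ref{fact:frs}. For large $N'$, the hashes take $3N'\log\Lambda+o(N')$ bits and the syndrome takes at most $N'/2$ bits. Given the sets, exhaustive search leaves at most $L_0$ candidates for each group. We translate these by any word with the given syndrome and apply Fact~\ref{fact:frs}.
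\end{proof}

\section{Alignment Under Dense Edits}\label{sec:align}

This section is independent of the previous two. We consider strings $x\in\{0,1\}^n$, cut into $N=n/B$ consecutive \emph{blocks} $x_1,\dots,x_N$ of length $B$.

Let $a$ divide $B$. The \emph{profile} $W_a(z)$ of $z\in\{0,1\}^B$ is the list of Hamming weights of its $B/a$ consecutive windows of length $a$. For a profile $\omega$ and a string $z'$ of any length, define
\[
\dist(z',\omega):=\min\{\ED(z',z):\ W_a(z)=\omega\}.
\]
One edit to $z'$ changes this quantity by at most one. The next lemma says that a profile is hard to imitate, even with many edits in every window.

\begin{lemma}\label{lem:rare}
There is an absolute constant $a_*\geq2^{25}$ such that the following holds for all $a\geq a_*$ dividing $B$. For every profile $\omega$, a uniformly random string $z'$ of any given length satisfies
\[
\Pr\big[\dist(z',\omega)\leq2a^{-4/5}B\big]\leq2^{-B/a}.
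\]
\end{lemma}
\begin{proof}
Let $v=B/a$. If the event occurs, then $z'$ splits into $v$ consecutive pieces, where piece $i$ has $\omega_i+d_i$ ones and $a-\omega_i+d_i'$ zeros, and
\[
\sum_i\big(|d_i|+|d_i'|\big)\leq2a^{1/5}v.
\]
The number of such integer vectors $(d_i,d_i')_i$ is at most
\[
2^{2v}\binom{\lfloor2a^{1/5}v\rfloor+2v}{2v}\leq(11a^{1/5})^{2v}.
\]
Fixing the vector fixes the length and the weight of every piece. At most $4a^{-4/5}v\leq v/10$ pieces are shorter than $a/2$. Each of the others has its prescribed weight with probability at most $(2/a)^{1/2}$, independently. So the probability of the event is at most
\[
\big(121\,a^{2/5}(2/a)^{9/20}\big)^v\leq\big(166\,a^{-1/20}\big)^v,
\]
which is at most $2^{-v}$ for large $a$.
\end{proof}

We now fix our scales. Let $\delta\leq1/a_*$, and define
\[
\eta_{-1}=\delta,\qquad a_j=\lceil1/\eta_{j-1}\rceil,\qquad\eta_j=a_j^{-4/5}.
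\]
As long as $a_j\geq a_*$, we have $\eta_j\geq(\eta_{j-1}/2)^{4/5}\geq\eta_{j-1}^{5/6}$. Let $J$ be the first index with $a_{J+1}<a_*$. Then
\begin{equation}\label{eq:scales}
\eta_J>\frac1{a_*}\qquad\text{and}\qquad\sum_{j=0}^J\log\frac1{\eta_{j-1}}\leq6\log\frac1\delta.
\end{equation}
Choose $B$, depending only on $\delta$, to be a multiple of $a_0,\dots,a_J$ so large that
\begin{equation}\label{eq:B}
\log B\leq\delta B\qquad\text{and}\qquad(20B/\delta)^2\cdot2B\cdot2^{-B/a_0}\leq\frac12.
\end{equation}

A \emph{false match at level $j$} is a pair $(u,I)$, where $I$ is an interval of positions disjoint from block $u$, such that
\[
\dist\big(x|_I,W_{a_j}(x_u)\big)\leq2\eta_jB.
\]
This forces $1\leq|I|\leq2B$. A \emph{chain} is a sequence of false matches $(u_1,I_1),(u_2,I_2),\dots$ at one level, with $u_1<u_2<\cdots$ and with the intervals disjoint and in increasing order. It is \emph{one-sided} if every $I_i$ lies to the right of block $u_i$, or every $I_i$ lies to the left of it.

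\begin{definition}\label{def:good}
Let $r=\lceil3\log n\rceil$ and $S=\lceil6rB/\delta\rceil$. The string $x$ is \emph{good} if at no level $0\leq j\leq J$ is there a one-sided chain of $r$ false matches whose blocks lie within $S$ consecutive positions and whose intervals lie within $S$ consecutive positions.
\end{definition}

\begin{lemma}\label{lem:good}
The following hold for all large $n$.
\begin{enumerate}[label=(\roman*)]
\item Goodness can be tested in polynomial time.
\item There is an explicit list of polynomially many masks in $\{0,1\}^n$ such that, for every $x'\in\{0,1\}^n$, the XOR of $x'$ with some mask is good.
\item In a good string, every chain has fewer than $\delta N$ members.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix two stretches of $S$ consecutive positions, one for the blocks and one for the intervals. There are at most $n^2$ choices. The number of ways to choose $r$ blocks and $r$ intervals in them is at most
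\[
\binom Sr^2(2B)^r\leq\big((20B/\delta)^2\cdot2B\big)^r.
\]
This is polynomial in $n$, which gives (i).

Fix such a choice and a level $j$, and let $x$ be uniform. Suppose that each $I_i$ lies to the right of block $u_i$. The bits to the left of $I_i$ determine $x_{u_i}$, and they determine whether the earlier pairs are false matches. So by Lemma~\ref{lem:rare}, all $r$ pairs are false matches with probability at most $2^{-rB/a_j}\leq2^{-rB/a_0}$. The other side is symmetric. By \eqref{eq:B}, the two stretches contain a forbidden chain with probability at most $2(J+1)2^{-r}$.

This event depends on at most $2S=O(\log n)$ bits. Take the masks from Fact~\ref{fact:mask}, with $2S$ coordinates and error $n^{-3}$. For a random mask, its XOR with $x'$ fails to be good with probability at most $n^2(2J+3)n^{-3}<1$. This gives (ii).

For (iii), a chain with at least $\delta N$ members has a one-sided subchain with at least $\delta N/2$ members. From it we form at least $\delta N/(3r)$ consecutive groups of $r$ members. The stretches spanned by the blocks of different groups are disjoint, and so are the stretches spanned by their intervals. Hence for some group the two stretches have total length at most $2n\cdot3r/(\delta N)\leq S$, and the string is not good.
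\end{proof}

Now suppose that $\ED(x,y)\leq\delta n$. View an optimal sequence of edits as a monotone lattice path from $(0,0)$ to $(n,|y|)$, in which diagonal steps copy a bit and the other steps are edits. Cut the path at one point above each block boundary of $x$. Let $y_u$ be the part of $y$ consumed by the $u$-th piece, and let $\kappa_u$ be the number of edits on that piece. Then
\[
\ED(x_u,y_u)\leq\kappa_u\qquad\text{and}\qquad\sum_u\kappa_u\leq\delta n.
\]
The receiver knows neither the $y_u$ nor the $\kappa_u$.

\begin{lemma}\label{lem:align}
Let $0\leq j\leq J$. Given $y$ and the profiles $W_{a_j}(x_1),\dots,W_{a_j}(x_N)$, one can compute in polynomial time sets $\cS_1,\dots,\cS_N$, each consisting of at most $(6B+1)^2$ strings of length at most $2B$, with the following property. If $x$ is good and $\ED(x,y)\leq\delta n$, then for all but $4\delta N/\eta_j$ blocks $u$,
\[
\kappa_u\leq\eta_jB\qquad\text{and}\qquad y_u\in\cS_u.
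\]
\end{lemma}
\begin{proof}
Write $\eta=\eta_j$ and $\omega_u=W_{a_j}(x_u)$. A \emph{matching} assigns to some of the blocks $u$ disjoint substrings $z_u$ of $y$, in increasing order, with $\dist(z_u,\omega_u)\leq\eta B$. Dynamic programming finds a largest matching. For matched $u$, extend $z_u$ by up to $2B$ positions on each side, and let $\cS_u$ consist of all substrings of the result that have length at most $2B$. For unmatched $u$, let $\cS_u$ be empty. We discard four sets of blocks, each of size at most $\delta N/\eta$.

First, we discard the blocks with $\kappa_u>\eta B$.

Second, we discard the unmatched blocks. The strings $y_u$ with $\kappa_u\leq\eta B$ form a matching, so a largest matching misses at most $\delta N/\eta$ blocks.

For the third set, fix one point of the lattice path for each cut point of $y$. Each $z_u$ then corresponds to a subpath, which consumes an interval $I_u$ of $x$. These subpaths share no steps, so the $I_u$ are disjoint and in increasing order. We discard the blocks whose subpath contains more than $\eta B$ edits. For the others, $\dist(x|_{I_u},\omega_u)\leq2\eta B$.

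Fourth, we discard the remaining blocks $u$ for which $I_u$ is disjoint from block $u$. These pairs form a chain, so there are fewer than $\delta N$ of them by Lemma~\ref{lem:good}(iii).

For any block $u$ that is left, $I_u$ shares a position with block $u$. The step that consumes this position lies on the subpath of $z_u$ and on the subpath of $y_u$. So $z_u$ and $y_u$ overlap or touch in $y$. Since $|y_u|\leq B+\kappa_u\leq2B$, we have $y_u\in\cS_u$.
\end{proof}

\section{Proof of Main Results}\label{sec:main}

We first combine Sections~\ref{sec:interp} and~\ref{sec:list}.

\begin{proof}[Proof of Theorem~\ref{thm:soft}]
We may assume that $|\Sigma|\geq2$ and $K\leq n\log|\Sigma|$, since otherwise the sketch can be $x$ itself. Let $\ell$ be a large prime, to be chosen in terms of $|\Sigma|$ and $\eps$, and use the parameters \eqref{eq:params}. In this proof, $o(1)$ denotes a quantity that tends to $0$ as $\ell\to\infty$, uniformly over all $n$ that are large in terms of $\ell$.

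Let $b=\lfloor\log q/\log|\Sigma|\rfloor$, and fix an injection of $\Sigma^b$ into $\F_q$. Take the smallest field $F$ in Fact~\ref{fact:tower} with $N\geq n/b$. After padding with known symbols, $x$ becomes a vector $X\in\F_q^N$. Taking products of the $w_i$ gives distributions on $\F_q$ under which $X$ has the same cost as $x$. Consecutive values of $N$ differ by a factor of two, so for large $n$,
\[
K\leq N\log q\leq5n\log|\Sigma|.
\]

Define $k$ by \eqref{eq:k}. Since $\ln q/\ln T=2+o(1)$ and $g/N=o(1)$, we have
\begin{equation}\label{eq:length}
(N-k+g)\log q\leq2K+o(1)\,N\log q.
\end{equation}
If $k<0$, we send $X$ in full, which is within this bound. So assume that $k\geq0$.

\emph{The sketch.} Since $k<N$, evaluation at $P_1,\dots,P_N$ is injective on $R(k)$, and its image has codimension at most $N-k+g$. The first part of the sketch is the syndrome of $X$ with respect to this code. Let $X^0$ be a word with the same syndrome, computed from the syndrome by a fixed rule. Then $X-X^0$ is the evaluation of a unique $f\in R(k)$.

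Choose a constant $M$, depending only on $\ell$, so large that the bound of Lemma~\ref{lem:local} is at most $\Lambda:=\lfloor q^{2sM/\ell}\rfloor$. Let $N'=\lceil N/M\rceil$ and $\Gamma=\F_q^M$. Let $z\in\Gamma^{N'}$ list the first $M$ coefficients of $f$ at each of $P_1,\dots,P_{N'}$. As $N'M>k$, the word $z$ determines $f$, by linear algebra. The second part of the sketch is $\tau(z)$ from Lemma~\ref{lem:prune}. Since $s/\ell=o(1)$, it has
\[
(3\log\Lambda+1)N'=o(1)\,N\log q
\]
bits. Together with \eqref{eq:length}, this shows that the sketch has at most $2K+\eps n$ bits once $\ell$ is large enough.

\emph{The decoder.} The decoder computes $X^0$, translates the distributions by it, and applies Theorem~\ref{thm:interp}. This gives a single nonzero $Q$ with $Q[f]=0$ for every $f$ that comes from a word with the given sketch and cost at most $K$.

At each of $P_1,\dots,P_{N'}$, it applies Lemma~\ref{lem:local} to obtain a set of at most $\Lambda$ candidates for the corresponding symbol of $z$. The nonzero coefficients of $Q$ lie in $R(D)$, so they have valuation at most $D$. Hence expansions to precision $D+O(1)$ suffice, and this step takes polynomial time.

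Lemma~\ref{lem:prune} now gives at most $L$ candidates for $z$, where $L$ depends only on $\ell$. The decoder converts them to words of $\Sigma^n$ where possible, and keeps those with the right sketch and cost.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hamming}]
Given $y\in[q]^n$, let $w_i(y_i)=1-p$, and let $w_i(a)=p/(q-1)$ for $a\neq y_i$. Every word within Hamming distance $pn$ of $y$ has cost at most $h_q(p)\,n\log q$. Apply Theorem~\ref{thm:soft} with $\eps/2$ in place of $\eps$, and take the fibers of $\sigma$.
\end{proof}

We turn to insertions and deletions, keeping the notation of Section~\ref{sec:align}. We first prove a list version of Theorem~\ref{thm:insdel}. In the rest of the paper, the constants in $O(\cdot)$ are absolute unless they carry a subscript.

\begin{theorem}\label{thm:list}
Fix $\delta\leq1/a_*$, and let $n$ be a large multiple of $B$. There is a sketch of $O(\delta n\log\frac1\delta)$ bits on $\{0,1\}^n$ such that, for every $y$, at most $O_\delta(1)$ good strings $x$ with a given sketch satisfy $\ED(x,y)\leq\delta n$. Both the sketch and these strings can be computed in deterministic polynomial time.
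\end{theorem}
\begin{proof}
For $0\leq j<J$, let $\chi_j$ be a coloring of $\{0,1\}^B$ in which distinct strings at edit distance at most $2\eta_jB$ receive different colors. By Fact~\ref{fact:ball}, a greedy coloring uses $2^{O(\eta_jB\log(1/\eta_j))}$ colors. For $z\in\{0,1\}^B$, define
\[
\psi_j(z)=\big(\chi_j(z),W_{a_{j+1}}(z)\big)\quad(0\leq j<J),\qquad\psi_J(z)=z.
\]
Let $\Sigma_j$ be the image of $\psi_j$. For all $0\leq j\leq J$,
\begin{equation}\label{eq:alphabet}
\log|\Sigma_j|=O\Big(\eta_jB\log\frac1{\eta_j}\Big).
\end{equation}
For $j<J$ this follows from $a_{j+1}=\lceil1/\eta_j\rceil$, and for $j=J$ it follows from \eqref{eq:scales}.

\emph{The sketch.} Let $K_j=\lceil C_1\delta n\log(1/\eta_{j-1})\rceil$, for a large absolute constant $C_1$. The sketch contains the profiles $W_{a_0}(x_u)$ of all the blocks, which take $O(\delta n\log\frac1\delta)$ bits. For each $0\leq j\leq J$, it also contains the sketch of
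\[
\big(\psi_j(x_1),\dots,\psi_j(x_N)\big)\in\Sigma_j^N
\]
given by Theorem~\ref{thm:soft}, with budget $K_j$ and $\eps=1$. This has at most $2K_j+N$ bits, and $N\leq\delta n$ by \eqref{eq:B}. By \eqref{eq:scales}, the total length is $O(\delta n\log\frac1\delta)$.

\emph{The decoder.} The decoder runs through the levels $j=0,\dots,J$. Each level returns a constant number of candidates, and the decoder follows all of them. Let $x$ be any good string with the given sketch and with $\ED(x,y)\leq\delta n$. We show that on some branch, the decoder begins level $j$ with
\begin{enumerate}[label=(\alph*)]
\item the profiles $W_{a_j}(x_u)$ of all blocks, and
\item lists $\cL_u\subseteq\{0,1\}^B$ of size at most $(6B+1)^2$, such that $x_u\in\cL_u$ for all $u$ outside a set $U_j$ with $|U_j|\leq4\delta N/\eta_{j-1}$.
\end{enumerate}
The decoder need not know $U_j$. For $j=0$, item (a) is part of the sketch, and (b) holds with empty lists and $U_0=[N]$.

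At level $j$, the decoder computes the sets $\cS_u$ of Lemma~\ref{lem:align}. Let $U_{j+1}$ be the set of exceptional blocks in that lemma, so that $|U_{j+1}|\leq4\delta N/\eta_j$. Let $w_u$ be the average of the following three distributions on $\Sigma_j$.
\begin{enumerate}
\item The law of $\psi_j(z)$, for $z$ uniform in $\cL_u$.
\item The law of $\psi_j(z)$, where we choose $y'\in\cS_u$ and $\kappa\in\{0,\dots,B\}$ uniformly, and then choose $z$ uniformly among the strings of length $B$ within edit distance $\kappa$ of $y'$.
\item The uniform distribution.
\end{enumerate}
Whenever a set to be sampled from is empty, we output a uniform element of $\Sigma_j$ instead. By Fact~\ref{fact:ball},
\[
\log\frac1{w_u(\psi_j(x_u))}\leq O(\log B)+
\begin{cases}
0&\text{if }u\notin U_j,\\
\kappa_u\log(17B/\kappa_u)&\text{if }u\in U_j\setminus U_{j+1},\\
\log|\Sigma_j|&\text{if }u\in U_j\cap U_{j+1}.
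\end{cases}
\]
For any $\kappa\geq0$ and $\lambda>0$ we have $\kappa\log(\lambda B/\kappa)\leq\lambda B$. Taking $\lambda=\eta_{j-1}$ gives
\[
\kappa_u\log\frac{17B}{\kappa_u}\leq\kappa_u\log\frac{17}{\eta_{j-1}}+\eta_{j-1}B.
\]
So the total cost of $(\psi_j(x_u))_u$ is at most
\[
O(N\log B)+\delta n\log\frac{17}{\eta_{j-1}}+|U_j|\,\eta_{j-1}B+|U_{j+1}|\log|\Sigma_j|.
\]
The first term is $O(\delta n)$ by \eqref{eq:B}, and the third is at most $4\delta n$ by (b). The last is $O(\delta n\log\frac1{\eta_j})$ by \eqref{eq:alphabet}. As $\eta_j\geq\eta_{j-1}$, the total is at most $K_j$ if $C_1$ is large enough. Thus Theorem~\ref{thm:soft} returns $O_\delta(1)$ candidates, one of which is $(\psi_j(x_u))_u$.

If $j=J$, that candidate is $x$. Otherwise it supplies (a) for level $j+1$, along with the colors $\chi_j(x_u)$. The decoder then sets
\[
\cL_u=\big\{z\in\{0,1\}^B:\ \chi_j(z)=\chi_j(x_u),\ \ED(z,y')\leq\eta_jB\text{ for some }y'\in\cS_u\big\}.
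\]
Each $y'$ contributes at most one string, by the choice of $\chi_j$. Moreover $x_u\in\cL_u$ whenever $u\notin U_{j+1}$. So (b) holds for level $j+1$.

There are $O_\delta(1)$ branches in all. The decoder outputs those resulting strings that are good, have the given sketch, and are within edit distance $\delta n$ of $y$.
\end{proof}

It remains to make decoding unique and to protect the sketch.

\begin{proof}[Proof of Theorem~\ref{thm:insdel}]
We construct a code for an edit fraction of $\delta/8$, which suffices after renaming $\delta$. Pad the message with fewer than $B$ zeros, so that its length $n$ is a multiple of $B$. By Lemma~\ref{lem:good}, the encoder can find a mask whose XOR with the message is a good string $x$.

The encoder computes the sketch of $x$ from Theorem~\ref{thm:list}, and then runs the decoder of that theorem with $y=x$. This gives all good strings $x'$ that have the same sketch and satisfy $\ED(x',x)\leq\delta n$. For each such $x'\neq x$, the encoder records a position at which $x$ and $x'$ differ, and the bit of $x$ at that position. These records and the index of the mask take $O_\delta(\log n)$ bits.

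Concatenate the sketch, the records and the index, and pad the result to a string $\beta$ of length $\lceil C_2\delta n\log\frac1\delta\rceil$, for a large absolute constant $C_2$. The codeword is $x$ followed by the encoding of $\beta$ from Fact~\ref{fact:sz}. Its length is $n+O(\delta n\log\frac1\delta)$, which gives the claimed rate. This length is at most $2n$ if $\delta_0$ is small enough.

An edit fraction of $\delta/8$ therefore amounts to at most $\delta n/4$ edits. The receiver cuts the received word after its first $n$ bits, and calls the first part $y$. This cut is within $\delta n/4$ positions of the image of the true boundary. So $\ED(x,y)\leq\delta n/2$, and the second part is within edit distance $\delta n/2$ of the encoding of $\beta$. For $C_2$ large enough, Fact~\ref{fact:sz} recovers $\beta$.

Using Theorem~\ref{thm:list}, the receiver lists the good strings that have the given sketch and are within edit distance $\delta n/2$ of $y$. One of them is $x$. Any other is within edit distance $\delta n$ of $x$, so it was on the encoder's list and contradicts one of the records. The receiver thus identifies $x$, and removes the mask to obtain the message.
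\end{proof}

\end{document}
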